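# Modularity of arithmetic special cycles and the full arithmetic Siegel–Weil formula for compact unitary Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the two main predictions of Kudla's arithmetic program for smooth integral models of compact unitary Shimura varieties of any dimension. The generating series of arithmetic special cycles is modular in every codimension. In top codimension its arithmetic degree is the central derivative of an Eisenstein series, and this identity includes the singular Fourier coefficients of every rank.

## 1. Introduction

Let $\mathcal M$ be an integral model, of absolute dimension $n$, of a unitary Shimura variety. Kudla's program [Ku] attaches to it formal series $\widehat\Theta_r=\sum_T\widehat Z_T\,q^T$ with coefficients in the arithmetic Chow groups $\widehat{\mathrm{CH}}{}^r(\mathcal M)$. It predicts that each $\widehat\Theta_r$ is modular, and that $\widehat{\deg}\,\widehat\Theta_n$ is the derivative of an Eisenstein series. The Kudla–Rapoport conjecture [KR], proved by Terstiege [Te] for $n=3$ and by Li–Zhang [LZ] in general, is the part of the second prediction that concerns positive definite $T$.

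### 1.1. Setting

Let $F$ be totally real of degree $d\ge2$ and let $E/F$ be a CM extension. Let $V$ be a hermitian space of dimension $n\ge2$, of signature $(n-1,1)$ at one real place and $(n,0)$ at the others. Fix an $O_E$-lattice $\Lambda\subset V$ and a CM type. Call the datum *induced* if $E=FE_0$ with $E_0$ imaginary quadratic and the CM type comes from $E_0$. A prime $p$ is *good* if one of the following holds.

- (a) $p$ is odd and unramified in $E$, and $\Lambda_p$ is self-dual.
- (b) The datum is induced, $p$ splits in $E_0$, and $\Lambda_p$ is self-dual.
- (c) The datum is induced, $n$ is even, $p$ is odd, ramified in $E_0$ and unramified in $F$, and $\Lambda_p^\vee=\pi^{-1}\Lambda_p$ for a uniformizer $\pi$ of $E_{0,p}$.

Fix a Hecke character $\chi$ of $E$ extending $\eta_{E/F}^n$, with $\chi=1$ for even $n$. Let $N\ge1$ be divisible by every prime that is not good or at which $\chi$ ramifies. Let $K\subset U(V)(\mathbb A_f)$ be arbitrary at $N$ and equal to the stabilizer of $\Lambda$ away from $N$. Let $\mathcal M$ be the Rapoport–Smithling–Zhang model of level $K$ [RSZ]. It is smooth and proper of relative dimension $n-1$ over $O_{\tilde E}[1/N]$, where $\tilde E\supset E$ is the reflex field.

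Every $V$ and every level is allowed for suitable $N$. The case $N=1$ occurs in arbitrarily large dimension. For example, take $E_0=\mathbb Q(\sqrt{-7})$, $F$ the cubic subfield of $\mathbb Q(\zeta_{37})$, $n\equiv2\pmod4$, and $V$ split at all finite places. When $N=1$ the datum is induced and $\tilde E=E$.

### 1.2. Results

Put $G_r=U(r,r)$. In §§3–4 we define classes $\widehat Z_T(y,g_f)$ for all $T\in\mathrm{Herm}_r(E)$, and their generating series $\widehat\Theta_r(g)$ on $G_r(\mathbb A)$. They are built from derived Kudla–Rapoport cycles, the Green forms of Garcia–Sankaran, and the metrized dual tautological bundle $\widehat L$. Let $e_T(y,g_f)$ be the Fourier coefficients of the central derivative $E'(g,0)$ of the incoherent Eisenstein series on $G_n$. Arithmetic degrees lie in
$$\mathbb C_N=\mathbb C\Big/\sum_{p\mid N}\overline{\mathbb Q}\log p ,\qquad \mathbb C_1=\mathbb C .$$

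**Theorem A.** *Put $c=-\frac1{4d}\int_{\mathcal M(\mathbb C)}c_1(\widehat L)^{n-1}$. For every $T\in\mathrm{Herm}_n(E)$, of any rank,*
$$\widehat{\deg}\,\widehat Z_T(y,g_f)=c\cdot e_T(y,g_f)\quad\text{in }\mathbb C_N .$$
*In particular, if $N=1$ then $\widehat{\deg}\,\widehat\Theta_n(g)=c\,E'(g,0)$.*

**Corollary.** *If $N=1$ and $T>0$ has size $r\le n$, the height of the derived special cycle $[\mathcal Z(T)]$ is*
$$\widehat{\deg}\big(\widehat L^{\,n-r}\mid[\mathcal Z(T)]\big)=c\lim_{t\to\infty}e_{\mathrm{diag}(T,0)}\big(\mathrm{diag}(t1_r,1_{n-r}),1\big).$$

**Theorem B.** *For $1\le r\le n$, the series $\widehat\Theta_r$ is a modular form of weight $n$ with values in $\widehat{\mathrm{CH}}{}^r(\mathcal M)_{\mathbb C}$. More precisely, there is a coefficientwise identity*
$$\widehat\Theta_r(g)=\sum_if_i(g)\,z_i+\mathsf a(\Xi(g)).$$
*Here the sum is finite, the $f_i$ are holomorphic automorphic forms of weight $n$, and $z_i\in\widehat{\mathrm{CH}}{}^r(\mathcal M)_{\mathbb C}$. The function $\Xi$ is smooth of weight $n$ on $G_r(F)\backslash G_r(\mathbb A)$, with values in smooth $(r-1,r-1)$-forms on $\mathcal M(\mathbb C)$, and $\mathsf a(\Xi)=(0,\Xi)$.*

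Both theorems are strongest when $N=1$. We do not treat the noncompact varieties that arise for $F=\mathbb Q$, nor the fibres at primes dividing $N$.

### 1.3. Earlier work

*The Siegel–Weil formula.* Formulas covering all $T$ were known only in small dimension, notably for Shimura curves [KRY]. For nonsingular $T$ see [Liu, GS, LZ, LL] and, more recently, [Luo, Li]. Garcia–Sankaran [GS] proved the archimedean part for all $T$, which leaves the heights of special cycles undetermined. Chen [Ch] proved the corank one case for $F=\mathbb Q$. Arithmetic volumes were computed by Bruinier–Howard [BH] and Guo [Gu]. Hörmann [Hö] computed heights of orthogonal special cycles over $\mathbb Q$, up to logarithms of a set of bad primes that depends on the cycle. Theorem A treats all coranks, with no exceptional primes depending on $T$, and with none at all if $N=1$.

*Modularity.* Modularity in arithmetic Chow groups was known for divisors [KRY, BHKRY, Qi]. In higher codimension and arbitrary dimension it was known in ordinary Chow groups: on generic fibres by Bruinier–Raum [BR] and, for all CM fields, Raum [Ra], and on orthogonal integral models over $\mathbb Q$ by Howard–Madapusi [HM]. Sankaran [Sa] proved modularity of individual Fourier–Jacobi coefficients with Green forms on orthogonal generic fibres. To my knowledge, Theorem B is the first modularity theorem in arithmetic Chow groups of arbitrary codimension.

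### 1.4. Method

We prove Theorem A by descending induction on the rank of $T$. At rank $k<n$, the errors form a theta series of weight $k$ that is also modular of weight $n$, so they vanish. Separating terms by weight is inspired by Yuan–Zhang [YZ]. Theorem A then supplies the one numerical statement needed to prove that the Fourier–Jacobi coefficients of $\widehat\Theta_r$ are modular. Convergence follows by Pollack's strategy of induction on the discriminant [Po], carried out with an $L^2$ argument that applies to non-holomorphic, non-cuspidal series.

## 2. Geometric preliminaries

Put $O=O_E[1/N]$ and $T[u]=u^*Tu$. Positivity always means total positivity. The symbols $\operatorname{tr}$ and $\operatorname{Nm}$ include the sum and product over real places. The letters $C,A$ denote positive constants that may change from line to line.

Arithmetic Chow groups of stacks are as in [Gi]. Cycles and relations have coefficients in $\overline{\mathbb Q}$, or in $\mathbb C$ when there is a subscript $\mathbb C$. Currents are complex valued. We have $\widehat{\deg}\,\mathsf a(\beta)=\frac12\int_{\mathcal M(\mathbb C)}\beta$, where $\mathcal M(\mathbb C)$ includes all embeddings of $\tilde E$. We often compute in the larger group of pairs (cycle, arbitrary current). There,
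$$\widehat{\mathcal L}\cap Y=(\operatorname{div}s,\,-\log\|s\|^2\delta_Y),\qquad \widehat{\mathcal L}\cdot(Z,\mathsf g)=\widehat{\mathcal L}\cap Z+\mathsf a\big(\mathsf g\,c_1(\widehat{\mathcal L})\big),$$
where $s$ is a rational section of $\mathcal L|_Y$.

The results on Shimura varieties that we quote are labelled (I1)–(I6).

**(I1) The model** [RSZ; LZ, Part 3]. The stack $\mathcal M$ carries abelian schemes $A_0,A$ with $O_E$-action, and $\mathrm{Hom}_{O_E}(A_0,A)$ has a positive definite hermitian form. Shrinking $K$ at $N$ gives finite étale covers.

The generic fibre is $\mathrm{Sh}(Z)\times\mathrm{Sh}(U(V))_K$, where $Z=\{z\in E^\times:z\bar z\in\mathbb Q^\times\}$. The group $Z(\mathbb A_f)$ acts on $\mathcal M$ by tensoring $A_0$ and $A$ with the same ideal. It preserves the cycles and the bundle $\widehat L$ defined below, and is transitive on $\mathrm{Sh}(Z)$. The variety $\mathrm{Sh}(U(V))_K$ and its special cycles are defined over $E$. By the reciprocity law and Hilbert 90, $\mathrm{Gal}(\bar E/E)$ is transitive on its geometric components. The same holds with $V$ replaced by the orthogonal complement of a positive subspace.

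A complex fibre above a real place $v$ of $F$ is a finite union of compact quotients of the ball $\mathbb D$ of negative lines in $V^{(v)}\otimes\mathbb C$. Here $V^{(v)}$ is the anisotropic space that is indefinite only at $v$ and agrees with $V$ at finite places.

**(I2) Special cycles** [KR; Ho; LL, §2; Ch]. Let $M$ be a projective $O$-module of finite rank and $T$ a hermitian form on $M_E$. Let $\mathcal Z(M,T)$, or $\mathcal Z(M)$, classify $O$-linear maps $x:M\to\mathrm{Hom}_{O_E}(A_0,A)[1/N]$ inducing $T$. A $K$-invariant $\overline{\mathbb Q}$-valued Schwartz function $\phi$ on $\mathrm{Hom}(M_E,V_N)$ defines a locally constant weight on it, and we discard the part of weight zero. For $N=1$ we take $\phi=1$.

Then $\mathcal Z(M)\to\mathcal M$ is finite and unramified. It is empty unless $T\ge0$, and its generic fibre is smooth of codimension $\operatorname{rank}T$.

By Grothendieck–Messing theory there is a line bundle $L$ on $\mathcal M$ with the following property. The obstruction to lifting $x:A_0\to A$ across a square-zero ideal $I$ is a functorial element of $L\otimes I$, which is $O$-linear in $x$. If $M$ has rank one and $T>0$, then $\mathcal Z(M)$ is étale locally a disjoint union of Cartier divisors, with normal bundle $\mathrm{Hom}_O(M,L)$.

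On a complex component, $\sum_x$ denotes the sum over $x:M_E\to V^{(v)}$ that induce $T$ and send $M$ into $\Lambda$ away from $N$, with weight $\phi(x)$. Here $\Lambda$ and $\phi$ are translated according to the component.

**(I3) Green forms** [GS, §§2, 4]. On $\mathbb D$, the fibre of $L$ at $z$ is $(V^{(v)}\otimes\mathbb C)/z^\perp$, so a vector $x$ gives a section $s_x$. Put $h(x)=4\pi|(x,z)|^2/|(z,z)|$. Metrize $\widehat L$ by $\|s_x\|^2=e^\gamma h(x)$, where $\gamma$ is Euler's constant, and put $\Omega=c_1(\widehat L)$. For one vector set
$$\xi(x)=\int_1^\infty e^{-th(x)}\frac{dt}t,\qquad \eta(x)=\frac i{2\pi}\frac{\partial h\wedge\bar\partial h}h,\qquad \mathsf k(x)=e^{-h(x)}(\Omega+\eta(x)).$$
For a tuple set $h(x)=\sum h(x_i)$ and $\mathsf k(x)=\prod\mathsf k(x_i)$. For a linearly independent tuple set
$$\mathsf g(x)=\int_1^\infty\sum_ie^{-th(x_i)}\prod_{j\ne i}\mathsf k(\sqrt t\,x_j)\,\frac{dt}t .$$
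The forms $\mathsf k$ and $\mathsf g$ are invariant under $x\mapsto xu$ for unitary $u$. Let $\delta_x$ be the current of integration on $\{s_x=0\}$. Then
$$dd^c\mathsf g(x)+\delta_x=\mathsf k(x),\qquad \mathsf g(x',x'')\equiv\mathsf g(x'')\,\delta_{x'}+\mathsf g(x')\,\mathsf k(x'').\tag{2.1}$$
Here $\equiv$ means that, after summing over a lattice orbit, the two sides have the same integral against every closed form on the compact quotient. Equivalently, they agree modulo $\operatorname{im}\partial+\operatorname{im}\bar\partial$. In particular, for a single vector $x''$,
$$t\frac d{dt}\mathsf g(x',\sqrt t\,x'')\equiv-\mathsf k(x')\,e^{-th(x'')}.\tag{2.2}$$

**Lemma 2.1.** *For a linearly independent tuple $x$ and a column vector $b$,*
$$\mathsf g(x)\,\mathsf k(xb)\equiv\mathsf g\big(x(1+bb^*)^{1/2}\big)\,\Omega+\log(1+|b|^2)\,\delta_x .$$

*Proof.* By unitary invariance assume $x=(x^-,x_0)$ and $xb=\sqrt u\,x_0$. Put $w=1+u$. The identity holds at $u=0$. Apply $u\,d/du$ to both sides, using $u\frac d{du}\mathsf k(\sqrt u\,x_0)=-dd^ce^{-uh(x_0)}$. By (2.1), the left side gives
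$$\delta_x-\mathsf k(x^-)e^{-wh(x_0)}(\Omega+\eta(x_0)).$$
By (2.2), the right side gives $\frac uw\big(\delta_x-\mathsf k(x^-)e^{-wh(x_0)}\Omega\big)$. The difference is $\frac1w\big(\delta_x-\mathsf k(x^-,\sqrt w\,x_0)\big)\equiv0$. ∎

## 3. Arithmetic special cycles

### 3.1. Definition

Let $M$ have rank $r\le n$. Let $y$ be a hermitian metric on the dual of $M$ at each archimedean place. In coordinates, write $y=aa^*$.

Suppose first that $T$ is nonsingular. By (I2), the normal cone of $\mathcal Z(M)\to\mathcal M$ embeds in $\mathrm{Hom}_O(M,L)$. Intersecting it with the zero section gives a class $[\mathcal Z(M)]\in\mathrm{CH}_{n-r}(\mathcal Z(M))$. Its horizontal part is the closure of the generic fibre. For dimension reasons, rational equivalences in this group involve only vertical subvarieties. Hence
$$\widehat Z(M,T,y,\phi)=\Big(\phi\cdot[\mathcal Z(M)],\ \sum_x\mathsf g(xa)\Big)$$
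is a well-defined class in $\widehat{\mathrm{CH}}{}^r(\mathcal M)$.

For a saturated submodule $R\subset M$ of rank $m$, give $R^\vee=\mathrm{Hom}_O(R,O_{\tilde E}[1/N])$ the quotient metric and put
$$\widehat c(R)=\widehat L^m+\widehat L^{m-1}\,\widehat c_1(\det R^\vee),\qquad\widehat c(0)=1.$$
For general $T$, let $R$ be the radical and define
$$\widehat Z(M,T,y,\phi)=\widehat Z(M/R,T,y,\phi)\cdot\widehat c(R).\tag{3.1}$$
On the right, $y$ and $\phi$ are restricted to maps that vanish on $R$. The class $\widehat c$ is multiplicative in exact sequences, so (3.1) holds for every saturated $R$ inside the radical. The definition is independent of coordinates.

We use three properties of $[\mathcal Z(M)]$ for $T>0$.

**(P1)** If $M=\bigoplus\mathfrak a_ie_i$, then $[\mathcal Z(M)]$ is the part on $\mathcal Z(M)$ of the refined product of the divisors $\mathcal Z(\mathfrak a_ie_i)$.

This can be checked one residue characteristic at a time. After adding level structure at another prime, the branches become global Cartier divisors $D_i$. Both classes are then the localized top Chern class of $\bigoplus\mathcal O(D_i)$ [Fu, §§14.1, 20.1]. In particular, for $r=n$ the degree is the Kudla–Rapoport intersection number.

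**(P2)** Let $\mathfrak P$ be a prime of $\tilde E$ above a prime $\mathfrak p$ of $O$. If $M'\subset M$ and $M'_{\mathfrak p}=M_{\mathfrak p}$, then over $O_{\tilde E,\mathfrak P}$ the stack $\mathcal Z(M)$ is open and closed in $\mathcal Z(M')$, and the two classes agree on it.

Indeed, let $I'\subset I$ be the two ideals. By linearity of the obstruction, $I'$ generates $I/I^2$. Now apply Nakayama's lemma.

**(P3)** For $0\ne\beta\in O$, near $\mathcal Z(x)$ we have $\mathcal Z(\beta x)=\mathcal Z(x)+\mathcal D$ with $\mathcal D$ effective. The bundle $\mathcal O(\mathcal D)|_{\mathcal Z(x)}$ is canonically trivial, and its tautological section is $\beta$.

Indeed, both normal bundles are $L$, and the obstruction for $\beta x$ is $\beta$ times that for $x$. This is a version of Terstiege's lemma on difference divisors [Te, §2.3].

### 3.2. A recursion

Let $M'\subset M$ be saturated of corank one, and assume $T'=T|_{M'}$ is nonsingular. We say that $T$ lies *over* $T'$. Use coordinates in which the first $r-1$ basis vectors span $M'_E$, and write $M/M'=\mathfrak a$. Take $a$ block upper triangular, so that
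$$xa=(x'a',x^\sharp),\qquad x^\sharp\in\sqrt{y''}\,(x''+\operatorname{span}x').$$
Let $\widehat L_{\mathfrak a}$ be $\widehat L\otimes\mathfrak a^{-1}$ with squared norm multiplied by $y''$.

Write the unweighted class $[\mathcal Z(M')]$ as $\sum m_YY$, and replace each $Y$ by its normalization. We define $\widehat{\mathcal L}_{T,Y}\in\widehat{\mathrm{Pic}}(Y)\otimes\overline{\mathbb Q}$ as a sum, weighted by $\phi$, over the connected components of $Y\times_{\mathcal Z(M')}\mathcal Z(M,T)$.

- A component that is étale of degree $e$ over $Y$ contributes $e\,\widehat L_{\mathfrak a}$.
- Any other component is locally a union of Cartier divisors on $Y$, and contributes that divisor.

If $Y$ is horizontal and $T$ is nonsingular, we use the Green function $\sum_{x''}\xi(\sqrt{y''}x'')$. If $T$ is singular and $Y$ is horizontal, the divisors that occur are vertical, and we use the Green function $0$. The construction does not depend on a splitting of $M\to\mathfrak a$.

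Suppose that $M=M'\oplus\mathfrak ae_r$ and that the weight along $Y$ is a function $\phi_1(x'')$. Since $\xi(x)+\log\|s_x\|^2\to0$ as $h(x)\to0$, the normal bundle formula of (I2) respects metrics. Therefore
$$\sum_{T\text{ over }T',\ T_{rr}=t}\widehat{\mathcal L}_{T,Y}=\widehat Z(\mathfrak a,t,y'',\phi_1)\big|_Y.\tag{3.2}$$

**Proposition 3.1.** *For every $T$ over $T'$, singular or not,*
$$\widehat Z(M,T,y,\phi)=\sum_Ym_Y\,\widehat{\mathcal L}_{T,Y}\cap Y+\mathsf a\Big(\sum_x\mathsf g(x'a')\,\mathsf k(x^\sharp)\Big).$$

*Proof.* For nonsingular $T$ this follows from (P1) and (2.1).

Let $T$ be singular, with radical $R$ of rank one. Put $M_1=M/R\supset M'$. Then $M_1/M'\cong O/\mathfrak b$ for an ideal $\mathfrak b$, and $R\cong\mathfrak{ab}$. Every $x$ vanishes on $R$, by anisotropy, so $x^\sharp=x'a'b$ for a vector $b$ independent of $x$. The metric on the dual of $M_1$ is $a'(1+bb^*)a'^*$. Comparing determinants, the metric on the dual of $R$ is $y''/(1+|b|^2)$. Thus
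$$\widehat c(R)=\widehat L_{\mathfrak a}+\big(\operatorname{div}\mathfrak b,\ \log(1+|b|^2)\big).$$

Choose a splitting $M=M'\oplus\mathfrak ae$. Horizontal components $Y$ inside $\mathcal Z(M_1)$ contribute $\widehat L_{\mathfrak a}$, and the others meet $\mathcal Z(M_1)$ only in special fibres. By (3.1) and Lemma 2.1, it remains to prove the following identity of vertical classes on $\mathcal Z(M_1)$:
$$\mathcal Z(\mathfrak ae)\cdot\big([\mathcal Z(M')]-[\mathcal Z(M_1)]\big)=\operatorname{div}(\mathfrak b)\cdot[\mathcal Z(M_1)].$$

Work at $\mathfrak P$ above $\mathfrak p$. If $\mathfrak p\nmid\mathfrak b$, both sides vanish by (P2). Otherwise let $x_0$ generate the image of $(\mathfrak ae)_{\mathfrak p}$ in $M_{1,\mathfrak p}$, and let $\beta$ generate $\mathfrak b_{\mathfrak p}$. Then $\beta x_0$ is primitive in $M'_{\mathfrak p}$. Complete it to a basis by $x_1,\dots,x_{r-2}$. These vectors and $x_0$ form a basis of $M_{1,\mathfrak p}$.

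Put $B=\prod_{i\ge1}\mathcal Z(x_i)$. By (P1)–(P3) and commutativity of divisor intersections, the left side is
$$\mathcal Z(x_0)\cdot\mathcal D\cdot B=\mathcal D\cdot\mathcal Z(x_0)\cdot B=\operatorname{div}(\beta)\cdot[\mathcal Z(M_1)].$$
These equalities hold with supports in $\mathcal D\cap\mathcal Z(x_0)$, which is vertical. ∎

**Corollary 3.2.** *If $M=M'\oplus\mathfrak ae_r$, $y=\mathrm{diag}(y',y'')$ and $\phi=\phi'\otimes\phi_1$, then for arbitrary $T'$ and $t$,*
$$\widehat Z(M',T',y',\phi')\cdot\widehat Z(\mathfrak a,t,y'',\phi_1)=\sum_{T\text{ over }T',\ T_{rr}=t}\widehat Z(M,T,y,\phi).$$
*All but finitely many terms are purely archimedean, and their sum converges as a current.*

*Proof.* Every contributing $T$ contains the radical of $T'$ in its own radical. So (3.1) reduces us to nonsingular $T'$. Now sum Proposition 3.1 over $T$ and use (3.2). ∎

### 3.3. Dependence on $y$

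Put $|T|=2+\|T\|$ and $\langle y\rangle=\|y\|+\|y^{-1}\|$.

**Lemma 3.3.** *Fix $M\subset E^r$ and $\phi$.*

1. *For $T\ge0$, we have $\widehat Z(T,y)-\widehat Z(T,1)=\mathsf a(\beta)$ with $\beta$ smooth and $\|\beta\|_\infty\le C(|T|\langle y\rangle)^A$.*
2. *For $T\not\ge0$, we have $\widehat Z(T,y)=\mathsf a(\beta_T)$ with $\beta_T$ smooth, and $\sum_{T\not\ge0}\|\beta_T\|_\infty e^{-2\pi\operatorname{tr}Ty}\le C\langle y\rangle^A$.*

*Proof.* On a compact fundamental set in $\mathbb D$, the majorant $2\pi\operatorname{tr}(x,x)+h(x)$ is comparable to a fixed Euclidean norm $\|x\|^2$, and $\eta(x)=O(\|x\|^2)$.

(1) Join $1$ to $y$ by a geodesic, which has length $O(\log\langle y\rangle)$. The induced metrics on the duals of $M/R$ and $R$ move with bounded speed. By (2.2) and (3.1), the derivative of the class is $\mathsf a$ of a smooth form bounded by $C\sum_x(1+\|xa\|)^{2r}e^{-h(xa)}$. This sum is polynomially bounded, because $h(xa)\ge h(x)/\langle y\rangle$ and $\|x\|^2\le C(|T|+h(x))$.

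(2) After a unitary change, $xa=(\tilde x,0)$ with $\tilde x$ linearly independent, and $\beta_T=\sum_x\mathsf g(\tilde x)\Omega^m$. If this sum is nonempty above $v$, then $T[a]$ has a negative eigenvalue $-\mu$ at $v$, and $h(xa)\ge4\pi\mu$. Since $T$ lies in a fixed lattice, $\mu^{-1}\le C(|T|\langle y\rangle)^A$. The defining integral then gives
$$|\mathsf g(\tilde x)|\le C\big((1+\|x\|)\langle y\rangle\big)^Ae^{-h(xa)}.$$
After multiplication by $e^{-2\pi\operatorname{tr}Ty}$, we are summing a polynomial times a Gaussian in $xa$ over a lattice. ∎

## 4. The two generating series

Let $P\subset G_r$ be the Siegel parabolic, with the usual elements $m(a)$ and $n(b)$. The Weil representation for $\chi$ and the standard additive character $\psi$ satisfies
$$\omega(m(a))\phi(x)=\chi(\det a)|\det a|_E^{n/2}\phi(xa),\qquad\omega(n(b))\phi(x)=\psi(\operatorname{tr}b(x,x))\phi(x).$$
For finite $v\nmid N$, let $K_{r,v}$ be the special maximal compact subgroup fixing $1_{\Lambda_v^r}$. At the other places take the standard one. For an Iwasawa decomposition $g=n(b)m(a)k$, put $y=a_\infty a_\infty^*$ and $\nu(g)=|\det a|_{\mathbb A_E}$.

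Fix $\phi\in\mathcal S(V_N^r)^K$ with values in $\overline{\mathbb Q}$. A superscript $N$ denotes the finite part away from $N$. Let $M\subset E^r$ be the $O$-lattice defined by $a^N$, and let $\phi_\infty$ be the Gaussian of the totally definite space of dimension $n$. Define
$$\widehat Z_T(y,g_f)=\psi(\operatorname{tr}b^NT)\,\chi(\det a^N)\,|\det a^N|_E^{n/2}\;\widehat Z\big(M,T,y,\omega(g_N)\phi\big),$$
$$W_T(g_\infty)=(\omega(g_\infty)\phi_\infty)(0)\,e^{2\pi i\operatorname{tr}T(b_\infty+iy)},$$
$$\widehat Z_T(g)=\widehat Z_T(y,g_f)\,W_T(g_\infty),\qquad\widehat\Theta_r(g)=\sum_T\widehat Z_T(g).$$
This is independent of the Iwasawa decomposition, since a contributing $T$ satisfies on $M$ the same integrality conditions as the form on $\Lambda$. The functions $\widehat Z_T$ are right invariant under a common open compact subgroup. They satisfy
$$\widehat Z_T(n(b)g)=\psi(\operatorname{tr}bT)\widehat Z_T(g),\qquad\widehat Z_T(m(u)g)=\widehat Z_{T[u]}(g)\quad(u\in GL_r(E)).\tag{4.1}$$
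The construction is compatible with enlarging $N$ and shrinking $K$. "Weight $n$" refers to the $K_{r,\infty}$-type of $\phi_\infty$.

For $r=n$, put
$$E(g,s)=\sum_{\gamma\in P(F)\backslash G_n(F)}\big(\omega(\gamma g)(\phi_\infty\otimes\phi\otimes1_{\Lambda^n})\big)(0)\;\nu(\gamma g)^s .$$
It vanishes at $s=0$. Write $E'(g,0)=\sum_Te_T(y,g_f)W_T(g_\infty)$.

**(I4) Generic modularity** [KM; Liu, Theorem 3.5]. The Schwartz form $\mathsf k(x)e^{-2\pi\operatorname{tr}(x,x)}$ has weight $n$. So the curvature of $\widehat\Theta_r$ is an automorphic theta series $\theta_{KM}$. Every linear form on $\mathrm{CH}^1(\mathcal M_{\mathbb Q})_{\mathbb C}$ sends $\widehat\Theta_1$ to a holomorphic automorphic form.

**(I5) The archimedean formula** [GS, Theorem 5.3]. There is a constant $c$ such that, for every $T\in\mathrm{Herm}_n(E)$,
$$D_T(g_f):=\widehat{\deg}\,\widehat Z_T(y,g_f)-c\,e_T(y,g_f)$$
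is independent of $y$.

The currents of [GS] agree with ours up to exact terms and terms independent of $y$. Their theorem concerns standard sections. Translating by $g_f$ changes a standard section by $s$ times a section with the same archimedean part. This changes $E'$ by a holomorphic form, so (I5) holds for all $g_f$.

The constant can be read off at $T=0$, taking $g_f=1$ and $\phi(0)=1$. By (3.1), the degree is a constant minus $\frac1{2d}\big(\int\Omega^{n-1}\big)\log\operatorname{Nm}\det y$. The constant term of $E$ is $(\operatorname{Nm}\det y)^s+c_n(s)(\operatorname{Nm}\det y)^{-s}$ with $c_n(0)=-1$, plus terms that decay when $y$ is scaled to infinity. Hence $c$ is the rational number in Theorem A.

**(I6) The Kudla–Rapoport formula.** If $T>0$ has size $n$, then $D_T(g_f)=0$ in $\mathbb C_N$.

Both terms of $D_T$ vanish unless there is exactly one finite place $v$ at which $V$ does not represent $T$. This place is nonsplit. If $v$ lies over a prime of type (a), the assertion is the semi-global theorem of [LZ, §13], with the same constant as at infinity [LZ, §15]. For type (c) it is [LL, Theorem 2.7], globalized by the same uniformization argument [LL, §4]. In both cases one chooses a basis of $M$ at $p$ and absorbs the rest of $g_f$ into the Schwartz function. If $v\mid p\mid N$, the degree is zero and $e_T\in\overline{\mathbb Q}\log p$. Indeed, the Whittaker function at $v$ lies in $\overline{\mathbb Q}[p^{\pm s}]$, and the product of the other factors is algebraic by the classical Siegel–Weil formula.

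We now extract from (I4) all of the modularity of $\widehat\Theta_1$ except one number per component. This is the "almost modularity" principle of Mihatsch–Zhang [MZ]. A *base class* on a stack $X$ is a metrized line bundle pulled back from $\operatorname{Spec}\Gamma(X,\mathcal O)$.

**Lemma 4.1.** *Let $\lambda:\widehat{\mathrm{Pic}}(\mathcal M)\to\mathbb C$ be a homomorphism that kills base classes and is given on the classes $\mathsf a(f)$ by a distribution. Then $\lambda(\widehat\Theta_1)$ converges absolutely and is automorphic. If $\lambda$ has values in $\mathbb C_N$ instead, then $\lambda(\widehat\Theta_1)$ is the coefficientwise reduction of such a series.*

*Proof.* The distribution has mass zero on each complex component, so it equals $dd^cG$ for a current $G$. The homomorphism $\lambda-\int G\wedge c_1(\cdot)$ kills every $\mathsf a(f)$. It also kills vertical divisors, which are base classes because $\mathcal M$ is smooth and proper. So it factors through $\mathrm{Pic}(\mathcal M_{\mathbb Q})\otimes\mathbb Q$. Lift it to $\mathbb C$ if necessary and apply (I4). ∎

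## 5. Proof of Theorem A

Suppose $T\not\ge0$. Lemma 3.3(2) and the moderate growth of $E'$ give $|D_T|e^{-2\pi\operatorname{tr}Ty}\le C\langle y\rangle^A$. Choose $y$ with $\operatorname{tr}Ty<0$ and scale it to infinity. This shows that $D_T=0$, already in $\mathbb C$. By (I6), only singular $T\ge0$ remain.

Let $\mathsf M_k$ be the space of holomorphic Hilbert modular forms of parallel weight $k$ on congruence subgroups. These spaces are linearly independent for different $k$. Each is spanned by forms with algebraic coefficients. Fix a $\overline{\mathbb Q}$-linear map $\rho:\mathbb C_N\to\overline{\mathbb Q}$. It suffices to show that $\rho D_T=0$.

**Step 1: reduction to block form.** The radical of a hermitian $O_E$-lattice has a rank one summand that is also a summand of the lattice. By (4.1) and its analogue for $E'$, we may therefore assume
$$T=\mathrm{diag}(T',0),\qquad g_f=m(\mathrm{diag}(a',a'')),$$
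after absorbing the compact part of $g_f$ into $\phi$. Shrinking $K$ multiplies $D_T$ by the degree of the cover. So we may also assume $\phi=\phi'\otimes\phi_1$.

Fix $(a'',\phi_1)$. For any $(T',a',\phi')$ with $T'\ge0$ of size $n-1$, put
$$f_{T'}=\sum_{T\text{ over }T'}\rho D_T(g_f)\,q^{T_{rr}}.$$
Let $f_0$ be this series for $T'=0$, $a'=1$ and some $\phi'$ with $\phi'(0)=1$.

**Step 2: weight $n$.** Put $\alpha=\widehat Z_{T'}(1,m(a'))\in\widehat{\mathrm{CH}}{}^{n-1}(\mathcal M)$. By the Galois transitivity in (I1), there is $\kappa_{T'}\in\overline{\mathbb Q}$ such that $\alpha-\kappa_{T'}\widehat L^{n-1}$ has degree zero on every geometric component of the generic fibre. Pairing with this class satisfies the hypotheses of Lemma 4.1.

Expand its pairing with $\widehat\Theta_1$ by Corollary 3.2. Subtract the corresponding partial Fourier coefficients of $cE'$, which are modular in the last variable. What remains is the reduction of a smooth modular form of weight $n$ whose coefficients are independent of $y''$ in $\mathbb C_N$. The coefficients are continuous and the kernel of $\mathbb C\to\mathbb C_N$ is countable. So they are constant, and the form is holomorphic. Applying $\rho$ gives
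$$f_{T'}-\kappa_{T'}f_0\in\mathsf M_n.\tag{5.1}$$

**Step 3: lower weight.** Let $T'$ have rank $k$, and assume $D_T=0$ whenever $\operatorname{rank}T>k$. The matrices of rank $k$ over $T'$ are
$$T_w=\begin{pmatrix}T'&T'w\\w^*T'&T'[w]\end{pmatrix},\qquad w\in E^{n-1}/\ker T'.$$
By (4.1) and invariance under an open compact subgroup, $w\mapsto D_{T_w}(g_f)$ is supported on a lattice and periodic modulo a sublattice. Hence
$$f_{T'}=\sum_w\rho D_{T_w}(g_f)\,q^{T'[w]}\in\mathsf M_k,\tag{5.2}$$
since this is a theta series of a positive definite quadratic space of dimension $2k$ over $F$. Its constant term is $\rho D_{\mathrm{diag}(T',0)}(g_f)$.

**Step 4: $f_0\in\mathsf M_n$.** The assumption of Step 3 holds for $k=n-1$. We first construct suitable matrices $T'>0$.

Choose orthogonal $x_1,\dots,x_{n-1}\in\Lambda$ with totally positive norms $t_i$. Take $a'=1$ and $\phi'\ge0$ with $\phi'(x)>0$. By Chebotarev's theorem there are totally positive $\pi_i\in O_F$, close to $1$ at the places dividing $N\operatorname{disc}E$, such that each $(\pi_i)$ is a product of two inert primes. We may take all these primes distinct and arbitrarily large. Put $T'=\mathrm{diag}(t_i\pi_i)$.

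At places dividing $N\operatorname{disc}E$, the matrix $T'$ is represented by a tuple close to $x$. At the other finite places, $\Lambda$ is self-dual and represents every integral form of rank $n-1$. So the generic special cycle is nonzero and effective, and $\kappa_{T'}\ne0$.

By (5.1) and (5.2), $f_0=f^{(n)}+f^{(n-1)}$ with $f^{(j)}\in\mathsf M_j$. Independence of weights gives $f_{T'}=\kappa_{T'}f^{(n-1)}$ for all these $T'$.

Fix $t\ne0$. We claim that $q^t$ does not occur in $f_{T'}$ once the primes are large. A contributing $T_w$ has entries in $J^{-1}O_E$, for an integer $J$ independent of the $\pi_i$. With $b=T'w$ we have
$$t=\sum_i\frac{b_i\bar b_i}{t_i\pi_i}.$$
Let $\mathfrak p\mid\pi_i$. Both $t$ and the other summands are $\mathfrak p$-integral, hence so is the $i$-th summand. Its valuation is odd or infinite, since $\mathfrak p$ is inert. So the $i$-th summand lies in $\pi_it_i^{-1}J^{-2}O_F$. It also lies between $0$ and $t$ at every real place. For large $\operatorname{Nm}\pi_i$ it must vanish, which proves the claim.

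Thus $f^{(n-1)}$ is constant. Its weight is positive, so it is zero.

**Step 5: induction.** Now (5.1) gives $f_{T'}\in\mathsf M_n$ for every $T'\ge0$. Let $k<n$ and suppose that $D_T=0$ in all ranks greater than $k$. For $T'$ of rank $k$, (5.2) gives $f_{T'}\in\mathsf M_n\cap\mathsf M_k=0$. Taking the constant term and using Step 1, we get $D_T=0$ in rank $k$. This proves Theorem A. ∎

The Corollary follows from (3.1), because $\sum_x\mathsf g(\sqrt t\,x)\to0$ as a current when $t\to\infty$. We also need the following consequence.

**Corollary 5.1.** *If $N=1$, then $\widehat{\deg}\big(\widehat\Theta_r\cdot\widehat L^{n-r}\big)$ converges absolutely and locally uniformly, and is automorphic on $G_r$.*

*Proof.* Evaluate Theorem A at $n(\mathrm{diag}(0,b))(g\times1)$ and integrate over adelic $b\in\mathrm{Herm}_{n-r}$ modulo rational points. Only the matrices $\mathrm{diag}(T,0)$ survive, so by (3.1) we obtain the stated series. The group of integration commutes with $G_r$. ∎

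## 6. Fourier–Jacobi coefficients

Use the Kähler form $-\Omega$. Let $\mathcal A^r$ be the space of pairs (cycle, arbitrary current) with complex coefficients, modulo principal pairs and currents with zero harmonic projection. It is an extension of $\mathrm{CH}^r(\mathcal M)_{\mathbb C}$ by a quotient of the finite-dimensional space of harmonic $(r-1,r-1)$-forms. Multiplication by $\widehat L$, and hence by $\widehat c(R)$, is defined on these spaces.

Fix a linear form $\lambda$ on $\mathcal A^r$, and put $f_T(g)=\lambda(\widehat Z_T(g))$. Embed $SL_2\subset G_1$ in $G_r$ through the last coordinate. Let $U$ be the unipotent radical of the parabolic with Levi factor $GL_{r-1}\times G_1$. It is generated by the $n(b)$ with $b_{rr}=0$ and the $m(u_\mu)$, where $u_\mu=\left(\begin{smallmatrix}1&\mu\\0&1\end{smallmatrix}\right)$.

**Proposition 6.1.** *For every $T'\in\mathrm{Herm}_{r-1}(E)$, the series $F_{T'}=\sum_{T\text{ over }T'}f_T$ converges absolutely and is left $SL_2(F)$-invariant. If $T'>0$, it converges locally uniformly.*

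*Proof.* Suppose $T'$ is singular. By (4.1) we may assume $T'=\mathrm{diag}(0_m,T_1)$. Decompose $g$ along the parabolic with Levi factor $GL_m\times G_{r-m}$. By (3.1), $F_{T'}$ is a multiple of the corresponding series on $G_{r-m}$ for the linear form $\lambda(\,\cdot\,\widehat c(R))$. The group $SL_2(F)$ does not change the $GL_m$ component. So we may assume that $T'$ is nonsingular.

By the Iwasawa decomposition we may write $g=jg_0$. Here $j\in U(\mathbb A)G_1(\mathbb A)$ varies, while $g_0$ is fixed and has the form $m(\mathrm{diag}(a',1))$ at all places not dividing $N$. The lattice $M'$ is then fixed. Apply Proposition 3.1.

The last term of that proposition contributes a sum over $x'$ of $\mathsf g(x'a')$ times a theta series in $x''$. This converges absolutely, and it is invariant by Poisson summation and (I4). What remains is $\sum m_YF_Y$. The series $F_Y(j)$ has coefficients $\lambda_Y(\widehat{\mathcal L}_{T,Y})$, with the scalar factors of §4, where $\lambda_Y(\widehat{\mathcal L})=\lambda(\widehat{\mathcal L}\cap Y)$.

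Call such a series *modular* if it converges absolutely and locally uniformly and is $SL_2(F)$-invariant. The series $F_Y$ is formally $U(F)$-invariant, since $\widehat{\mathcal L}_{T,Y}$ does not depend on a splitting.

**Case 1: $Y$ is vertical, or $\lambda_Y$ kills base classes.** Choose a prime $\ell\nmid N$. If $Y$ is vertical, require that $\ell$ is not its characteristic. If $Y$ is horizontal, require that $Y$ is smooth above $\ell$. In both cases $\lambda_Y$ descends to $\widehat{\mathrm{Pic}}(Y[1/\ell])$.

*Specializations.* Fix $u\in U(F_\ell)$. Pass to a sufficiently deep level at $N\ell$, and let $Y'$ be a component of the resulting finite étale cover of $Y[1/\ell]$. On $Y'$ the weight $\omega(ug_0)(\phi\otimes1_{\Lambda_\ell^r})$ is a function $\phi_1(x'')$. By (3.2), the series $g_1\mapsto F_Y(g_1u)$ on $G_1(\mathbb A)$, with terms collected according to $T_{rr}$, is a constant times $\lambda'(\widehat\Theta_1(g_1))$ for the function $\phi_1$. Here $\lambda'$ is restriction to $Y'$, followed by the norm to $Y[1/\ell]$ and by $\lambda_Y$. By Lemma 4.1,

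$(*)$ for $u\in U(F_\ell)$, the collected series $g_1\mapsto F_Y(g_1u)$ converges absolutely and is automorphic.

*Convergence.* Parametrize $T$ over $T'$ by writing $T=\mathrm{diag}(T',m)[u_w]$, so that $T_{rr}=m+T'[w]$. By strong approximation we may assume $j_f\in U(F_\ell)G_1(\mathbb A_f)$. Let $\alpha(w,m)$ be the coefficient at $y''=1$ if $m\ge0$, and let it be zero otherwise. It is supported on $w$ in a lattice $\Gamma^*$ and is periodic modulo a sublattice $\Gamma$.

The proof of Lemma 3.3, applied to divisors on $Y(\mathbb C)$, shows that replacing the coefficients by $\alpha$ changes $F_Y$ by an absolutely convergent series. It therefore suffices to show, for each $\varepsilon>0$, that
$$S_X=\max_{w_0}\sum_{\operatorname{tr}m\le X}|\alpha(w_0,m)|\,e^{-\varepsilon\operatorname{tr}m}$$
is bounded as $X\to\infty$. Here $w_0$ runs over representatives of $\Gamma^*/\Gamma$.

Choose $k$ so large that, for each $w_0$,
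$$\sum_{w\in w_0+\ell^k\Gamma^*,\ w\ne w_0}e^{-\varepsilon\operatorname{tr}(T'[w]-T'[w_0])}\le\tfrac12.$$
Translation by the elements $n(b)\in U(F_\ell)$ twists $\alpha$ by the characters of $\Gamma^*$ of $\ell$-power order. So $(*)$ shows that the collected series
$$\sum_{w\in w_0+\ell^k\Gamma^*}\ \sum_m\alpha(w,m)\,q^{m+T'[w]}$$
converges absolutely. Solving for the term $w=w_0$ in each coefficient gives $S_X\le C+\frac12S_X$. This proves convergence.

*Invariance.* Let $\gamma\in SL_2(F)$ and $g_1\in G_1(\mathbb A)$. The functions $u\mapsto F_Y(\gamma ug_1)$ and $u\mapsto F_Y(ug_1)$ are continuous and left $U(F)$-invariant. They agree on $U(F_\ell)$, by $(*)$ applied to $g_1^{-1}ug_1$. Since $U(F)U(F_\ell)$ is dense in $U(\mathbb A)$, they agree everywhere. So $F_Y$ is modular.

**Case 2: $Y$ is horizontal and $\lambda$ is arbitrary.** The ring $\Gamma(Y,\mathcal O)$ is the ring of $N$-integers of a number field. If $N>1$, then $\lambda_Y$ kills base classes, by Dirichlet's unit theorem and finiteness of the class group. So Case 1 applies.

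Let $N=1$. On base classes, $\lambda_Y$ is then a multiple of the arithmetic degree. So is
$$\mathrm{ht}_Y(\widehat{\mathcal L})=\widehat{\deg}\big(\widehat{\mathcal L}\cdot\widehat L^{n-r}\mid Y\big),$$
and this multiple is nonzero because $L^{-1}$ is ample on the generic fibre. By Case 1, it suffices to treat the series $F_Y^{\mathrm{ht}}$ attached to $\mathrm{ht}_Y$.

Take $\lambda=\widehat{\deg}(\,\cdot\,\widehat L^{n-r})$. Then $F_{T'}$ is modular by Corollary 5.1. Its archimedean and vertical contributions are modular by what we have proved. So the sum of the $F^{\mathrm{ht}}_Y$ over all horizontal $Y\subset\mathcal Z(M')$ is modular. This holds for every lattice $M'$.

The generic fibre of $\mathcal Z(M')$ is a finite disjoint union of pieces $Z^\circ(M_1)$, indexed by lattices $M_1\supset M'$. On $Z^\circ(M_1)$, the lattice $M_1$ is the largest one to which $x'$ extends. For $Y$ in the closure of $Z^\circ(M_1)$, the series $F_Y^{\mathrm{ht}}$ formed with $M'$ and with $M_1$ differ by a constant factor, since they impose the same conditions on $x''$. By descending induction on lattices, the sum of the $F_Y^{\mathrm{ht}}$ over the components of each $Z^\circ(M_1)$ is modular.

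By Witt's extension theorem for unimodular forms [Fi], $U(\Lambda_v)$ is transitive on isometric embeddings $M_{1,v}\to\Lambda_v$ with saturated image. In type (c), apply the theorem to the skew-hermitian form $\pi^{-1}(\ ,\ )$. Hence $Z^\circ(M_1)$ is a single Shimura variety for $Z\times U(V_0)$, where $V_0=(x')^\perp$. Since $\tilde E=E$, (I1) shows that $Z(\mathbb A_f)$ permutes its irreducible components transitively. The terms $F_Y^{\mathrm{ht}}$ of the sum are therefore all equal, and each is modular. ∎

## 7. Convergence and proof of Theorem B

Write $c_T(y,g_f)=\lambda(\widehat Z_T(y,g_f))$.

**Proposition 7.1.** *For $g_f$ in a compact set and $T\ge0$, we have $|c_T(1,g_f)|\le C|T|^A$.*

*Proof.* We use induction on $r$.

**Step 1: singular $T$.** Only $T$ in a fixed lattice contribute. By Siegel's lemma there is $u\in GL_r(E)$ with $T[u]=\mathrm{diag}(T_1,0)$ and $T_1>0$, such that $u^{\pm1}$ have bounded denominators and size at most $C|T|^A$. By (4.1), Lemma 3.3(1) and (3.1), the bound follows from the inductive hypothesis for finitely many linear forms $\lambda(\,\cdot\,\widehat c(R))$.

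**Step 2: reduction theory.** Consider pairs $(T,g)$ with $T>0$ and $y(g)=T^{-1}$. Call $\Delta=\nu(g)^{-1}$ the discriminant of the pair. For $g_f$ in a compact set, $\Delta\asymp\operatorname{Nm}\det T$. Put
$$B(X)=1+\sup\{|f_T(g)|:\Delta\le X\}.$$
Both $\Delta$ and $|f_T(g)|$ are preserved by the operations in (4.1).

By reduction theory, every pair with $f_T(g)\ne0$ is equivalent to one in which $g_f$ lies in a fixed compact set $\mathcal C$ and $T$ is comparable at all real places to $\mathrm{diag}(t_1,\dots,t_r)$, with real numbers $1\ll t_1\ll\dots\ll t_r$. In particular $B(X)$ is finite. For such a reduced pair, with upper left block $T'$,
$$\|T^{\pm1}\|\le C\Delta^A,\qquad\operatorname{Nm}\det T'\le C\Delta^{1-1/r}.$$
We will prove
$$B(X)\le CX^AB\big(CX^{1-1/r}\big).\tag{7.1}$$
Iterating (7.1) shows that $B$ grows polynomially. Together with Lemma 3.3(1), this gives the proposition.

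Fix a reduced pair $(T^0,g)$ with block $T'$ and discriminant $\Delta$. All constants below are independent of this pair.

**Step 3: an inequality on $SL_2$.** Put $y'=|T'|^{-1}1_{r-1}$ and $g_0=m(\mathrm{diag}(\sqrt{y'},1))\,g_f$. For $\sigma\in SL_2(\mathbb A)$, put
$$\mathcal P(\sigma)=\int_{U(F)\backslash U(\mathbb A)}|F_{T'}(u\sigma g_0)|^2\,du.$$
By Proposition 6.1, $\mathcal P$ is continuous and left $SL_2(F)$-invariant. It is also right invariant under $SO(2)^d$.

Choose $c_0>0$ and a compact open set $\mathcal C_1\subset SL_2(\mathbb A_f)$, containing $1$ and left invariant under $n(\widehat O_F)$, such that the following holds. The elements $n(x)m(\sqrt t)k\sigma_f$ with $k\in SO(2)^d$, $\sigma_f\in\mathcal C_1$ and all $t_v\ge c_0$ cover $SL_2(F)\backslash SL_2(\mathbb A)$. For $t\in\mathbb R_{>0}^d$, put
$$Q(t)=\int_{\mathcal C_1}\int_{F\backslash\mathbb A}\mathcal P\big(n(x)m(\sqrt t)\sigma_f\big)\,dx\,d\sigma_f.$$

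Let $0<\varepsilon\le c_0/4$ and restrict $x$ to a fundamental domain. The region $t\in[\varepsilon,2\varepsilon]^d$ is covered by $O(\varepsilon^{-A})$ rational translates of the region $t\in[c_0,C\varepsilon^{-A}]^d$. Indeed, the matrices that move its points into a Siegel set have bounded denominators and size $O(\varepsilon^{-A})$. Therefore
$$\int_{[\varepsilon,2\varepsilon]^d}Q(t)\,dt\le C\varepsilon^{-A}\int_{[c_0,C\varepsilon^{-A}]^d}Q(t)\,dt.\tag{7.2}$$

**Step 4: unfolding.** Choose a lattice $\Gamma\subset E^{r-1}$ so small that $m(u_\mu)$, for $\mu\in\widehat\Gamma$, fixes each point of $\mathcal C_1\mathcal C$ modulo the level. For each $g'\in\mathcal C_1g_f$, choose representatives $T=\mathrm{diag}(T',m)[u_w]$ of the contributing $T\ge0$ over $T'$, with $w$ in a fixed bounded fundamental domain for $\Gamma$. Put
$$S(t)=\int_{\mathcal C_1g_f}\ \sum_{T\text{ representative}}|c_T(1,g')|^2\,e^{-4\pi\operatorname{tr}mt}\,dg'.$$

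By Parseval's identity, $Q(t)$ is a fixed multiple of
$$\operatorname{Nm}(t\det y')^n\int_{\mathcal C_1g_f}\int_{E_\infty^{r-1}/\Gamma}\ \sum_{T\text{ over }T'}|c_T(y_\mu,g')|^2e^{-4\pi\operatorname{tr}Ty_\mu}\,d\mu\,dg'.$$
Here $y_\mu=u_\mu\,\mathrm{diag}(y',t)\,u_\mu^*$, so that
$$\operatorname{tr}Ty_\mu=\operatorname{tr}T'y'+\operatorname{tr}t\,(m+T'[w+\mu]).$$

Replace $c_T(y_\mu,g')$ by zero if $T\not\ge0$. If $T\ge0$, replace it by the value at $y=1$ of the representative of $T$. By (4.1) and Lemma 3.3, this changes the $L^2$ norm by $O((\Delta\langle t\rangle)^A)$. The sum over $\Gamma$ now unfolds the integral over $\mu$ to a Gaussian integral. We obtain
$$Q(t)^{1/2}=\varkappa\,(\operatorname{Nm}t)^{(n-r+1)/2}\Big(S(t)^{1/2}+O\big((\Delta\langle t\rangle)^A\big)\Big),$$
where $\varkappa>0$ is independent of $t$ and $\varkappa^{\pm1}\le C\Delta^A$. In particular $S(t)$ is finite.

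The function $S$ is decreasing in each variable, and $\varkappa$ cancels in (7.2). Hence
$$S(2\varepsilon)\le C\varepsilon^{-A}\big(S(c_0)+\Delta^A\big)\qquad(0<\varepsilon\le c_0/4).\tag{7.3}$$

**Step 5: absorbing the tail.** Taking $\varepsilon=c_0/4$ gives $S(c_0/2)\le C_1(S(c_0)+\Delta^A)$. Choose $m_0$ with $C_1e^{-2\pi c_0m_0}\le\frac12$. The terms with $\operatorname{tr}m>m_0$ on the right contribute at most half of the left side. So
$$S(c_0)\le S(c_0/2)\le2C_1\big(S_{\mathrm{low}}+\Delta^A\big),$$
where $S_{\mathrm{low}}$ is the part of $S(c_0)$ with $\operatorname{tr}m\le m_0$.

This part has $O(\Delta^A)$ terms, each with $|T|\le C\Delta^A$. The singular ones are bounded by Step 1. The others satisfy
$$\operatorname{Nm}\det T=\operatorname{Nm}m\cdot\operatorname{Nm}\det T'\le C\Delta^{1-1/r}.$$
Using Lemma 3.3(1) again, $S(c_0)\le C\Delta^AB(C\Delta^{1-1/r})^2$. Finally apply (7.3) with $\varepsilon=c_0/(4|T^0|)$ and keep only the term representing $T^0$. This proves (7.1). ∎

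*Proof of Theorem B.* By Proposition 7.1 and Lemma 3.3, $\lambda(\widehat\Theta_r)$ converges absolutely and locally uniformly for every linear form $\lambda$ on $\mathcal A^r$. The Gaussian estimates of Lemma 3.3 also bound derivatives in $y$, so the sum is smooth. It is invariant under $P(F)$ by (4.1) and under $SL_2(F)$ by Proposition 6.1. These groups generate $G_r(F)$.

If $\lambda$ factors through $\mathrm{CH}^r(\mathcal M)_{\mathbb C}$, then $\lambda(\widehat\Theta_r)$ is holomorphic, of fixed weight and level. Such forms make up a finite-dimensional space. So the image of $\widehat\Theta_r$ in $\mathrm{CH}^r(\mathcal M)_{\mathbb C}$ is a finite sum $\sum f_i\bar z_i$. Lift each $\bar z_i$ to $z_i\in\widehat{\mathrm{CH}}{}^r(\mathcal M)_{\mathbb C}$, and put $\Psi=\widehat\Theta_r-\sum f_iz_i$.

The image of $\Psi$ in $\mathcal A^r$ is automorphic and lies in the image of the harmonic forms. Lift it linearly to an automorphic function $\Xi_1$ with values in harmonic forms. The curvature of $\Psi$ is automorphic by (I4), and its values are exact forms. By Hodge theory it equals $dd^c\Xi_2$, where $\Xi_2$ is automorphic and has zero harmonic projection.

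Each coefficient of $\Psi-\mathsf a(\Xi_1+\Xi_2)$ has zero image in $\mathcal A^r$ and zero curvature. It is therefore $\mathsf a(\beta)$ for a $dd^c$-closed current $\beta$ with zero harmonic projection. Such a current lies in $\operatorname{im}\partial+\operatorname{im}\bar\partial$, so the coefficient vanishes. Take $\Xi=\Xi_1+\Xi_2$. ∎
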